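\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[top=2.7cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\Th}{T_{\mathrm h}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1}}
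\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Null-controllability of linear and quasilinear\\ hyperbolic-parabolic systems in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Systems that couple transport and heat equations have a general control theory on the circle, when they are linear with constant coefficients. In higher dimension they have been studied one model at a time. We give a theory that holds in any dimension.

We first consider a symmetric hyperbolic system coupled at order one with a parabolic system, with variable coefficients, on a compact manifold with or without boundary. We prove that the critical time for null-controllability is the control time of an explicit reduced hyperbolic system. After this time, the only obstruction is the Fattorini--Hautus test. On a closed manifold, we estimate this time by means of rays.

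We then prove that every quasilinear symmetric hyperbolic-parabolic system on the $n$-dimensional torus is locally exactly controllable to its constant equilibria, in any time larger than the geometric control time of its hyperbolic block. There is no restriction on the number of equations, on the coupling, or on the multiplicities of the characteristics.

The proofs rest on a backward estimate: the state at a given time is bounded by the state at a later time and by a local observation of the parabolic component.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Hyperbolic-parabolic systems}

Let $\Omega$ be the interior of a smooth compact connected Riemannian manifold $\overline\Omega$ of dimension $n\geq1$, with or without boundary. Our first object is the control system
\begin{equation}\label{Sys}\tag{Sys}
\begin{cases}
\partial_t f_1+\cA f_1+C_{12}f_2=\cB u_1&\text{in }(0,T)\times\Omega,\\
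\partial_t f_2+\cD f_2+C_{21}f_1=u_21_{\omega_0}&\text{in }(0,T)\times\Omega,\\
f_2=0\text{ on }(0,T)\times\partial\Omega,\qquad f(0)=f_0,
\end{cases}
\end{equation}
where
\begin{itemize}
\item the state $f=(f_1,f_2)$ takes its values in $\C^{d_1}\times\C^{d_2}=\C^d$,
\item $\cB$ is a bounded operator from a Hilbert space $U$ to $L^2(\Omega)^{d_1}$, and $\omega_0\subset\Omega$ is open and nonempty,
\item the controls are $u_1\in L^2(0,T;U)$ and $u_2\in L^2((0,T)\times\omega_0)^{d_2}$.
\end{itemize}
The operators $\cA,\cD,C_{12},C_{21}$ are differential operators whose coefficients are smooth on $\overline\Omega$ and independent of time. Our hypotheses are the following.
\begin{itemize}
\item[(H.1)] $\cA=\cA_0+K$, where $K$ is a matrix-valued function and $\cA_0$ is a skew-adjoint realization in $L^2(\Omega)^{d_1}$ of an operator of order at most one. Its domain contains $C_c^\infty(\Omega)^{d_1}$ and is stable under multiplication by scalar functions of $C^\infty(\overline\Omega)$.
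\item[(H.2)] $C_{12}$ and $C_{21}$ have order at most one.
\item[(H.3)] $\cD$ has order two, and one of the following holds.
\begin{itemize}
\item[(a)] Its principal part is $-D(x)\Delta$, and the eigenvalues of the matrix $D(x)$ have positive real part for every $x\in\overline\Omega$.
\item[(b)] $\Omega=\T^n=(\R/2\pi\mathbb Z)^n$, the four operators have constant coefficients, and the principal symbol $B(\xi)$ of $\cD$ satisfies $B(\xi)+B(\xi)^*>0$ for $\xi\neq0$.
\end{itemize}
\end{itemize}
Thus $\cA$ is a symmetric hyperbolic operator with conservative boundary conditions. We write $\partial_tf+\cL f$ for the left-hand side of \eqref{Sys}. The system is well posed in $L^2(\Omega)^d$ (Section~\ref{sec:wp}).

\begin{definition}
A state $f_0\in L^2(\Omega)^d$ is null-controllable in time $T$ if some controls $(u_1,u_2)$ give $f(T)=0$. The system is null-controllable in time $T$ if all states are.
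\end{definition}

Beauchard, Koenig and Le Balc'h~\cite{BKL} found the minimal control time when $\Omega$ is the circle and the coefficients are constant. They presented their work as a first step towards a unified theory. We pursue this program by
\begin{itemize}
\item identifying the critical time in any dimension, with variable coefficients and boundaries,
\item relating it to the geometry of the hyperbolic block,
\item passing to the quasilinear systems of continuum mechanics.
\end{itemize}

\subsection{Statement of the results}

\subsubsection{Reduction to a hyperbolic system, critical time}

A hyperbolic wave of spatial frequency $\xi$ has a time frequency $O(|\xi|)$. For such a wave, $\partial_tf_2$ is negligible compared with $\cD f_2$, which suggests eliminating $f_2$. We fix a large constant $\kappa$ and introduce the \emph{reduced system}
\begin{equation}\label{Red}
\partial_th+\cH h=\cB u_1,\qquad \cH=\cA-C_{12}(\cD+\kappa)^{-1}C_{21},
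\end{equation}
where the inverse is taken with Dirichlet conditions. The operator $\cH-\cA$ is bounded on $L^2(\Omega)^{d_1}$, so $\cH$ generates a group. Let $\Th\in[0,+\infty]$ be the infimum of the times in which the states that \eqref{Red} reaches from $0$ form a subspace of finite codimension. We also set
\[
\cO g=(\cB^*g_1,\;g_2|_{\omega_0}),\qquad
\cN=\{g_0\in L^2(\Omega)^d;\ \cO e^{-t\cL^*}g_0=0\text{ for all }t\geq0\}.
\]

\begin{theorem}\label{th:lin}
Assume \textup{(H.1)--(H.3)}.
\begin{enumerate}
\item If $T<\Th$, the system \eqref{Sys} is not null-controllable in time $T$.
\item If $T>\Th$, then $\cN$ has finite dimension and the set of null-controllable states in time $T$ is $\cN^\perp$. In particular, \eqref{Sys} is null-controllable in time $T$ if and only if it passes the Fattorini--Hautus test: no eigenfunction $\varphi$ of $\cL^*$ satisfies $\cO\varphi=0$.
\end{enumerate}
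\end{theorem}

The parabolic control region $\omega_0$ is arbitrary and has no influence on $\Th$. The hyperbolic control operator $\cB$ is arbitrary as well. The matrix $D(x)$ may have complex eigenvalues and Jordan blocks that vary with $x$.

\subsubsection{Geometric control time}

Assume that $\partial\Omega=\emptyset$. The principal symbol of $\cA$ is $ia(x,\xi)$ with $a$ Hermitian.

\begin{definition}\label{def:ray}
A \emph{ray} is a locally Lipschitz curve $t\mapsto(x(t),\xi(t))\in T^*\Omega\setminus0$ with the following two properties. Some constant $\lambda$ is an eigenvalue of $a(x(t),\xi(t))$ for every $t$. For almost every $t$, the velocity $(\dot x,\dot\xi)$ lies in the convex hull of the vectors
\[
\big(\langle\partial_\xi a\,v,v\rangle,\,-\langle\partial_xa\,v,v\rangle\big),\qquad v\in\ker\big(a(x(t),\xi(t))-\lambda\big),\quad|v|=1.
\]
For $E\subset\Omega$, we denote by $T^*(E)$ the supremum of the lengths of the time intervals during which some ray satisfies $x(t)\notin E$.
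\end{definition}

When the eigenvalues $\lambda_j(x,\xi)$ of $a$ have constant multiplicities, the rays are the integral curves of the Hamiltonian fields of the $\lambda_j$.

\begin{theorem}\label{th:geom}
Assume \textup{(H.1)--(H.3)} and $\partial\Omega=\emptyset$. Let $\omega$ be a nonempty open set, $\cB=1_\omega$ and $\omega_0=\omega$.
\begin{enumerate}
\item We have $\Th\leq T^*(\omega)$.
\item If the multiplicities are constant, then $\Th\geq T^*(\overline\omega)$.
\item If $\Omega=\T^n$ and the coefficients are constant, then \eqref{Sys} is null-controllable in every time $T>T^*(\omega)$.
\end{enumerate}
\end{theorem}

Take $n=1$, constant coefficients and $\omega$ not dense. Then $T^*(\omega)$ and $T^*(\overline\omega)$ both equal the length of the largest gap of $\omega$ divided by the slowest transport speed, and we recover the minimal time of~\cite{BKL}.

\subsubsection{Quasilinear systems}

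On $\T^n$, we now consider real systems of the form
\begin{equation}\label{NL}\tag{QL}
\begin{cases}
\partial_tf_1+\sum_jA_j(f)\partial_jf_1=G_1(f,\nabla f_2)+u_11_\omega,\\
\partial_tf_2-\sum_{j,l}B_{jl}(f)\partial_j\partial_lf_2=G_2(f,\nabla f)+u_21_\omega,
\end{cases}\qquad f(0)=f_0.
\end{equation}
The coefficients are smooth near $0$, and $G_1,G_2$ vanish at $0$, so that $f=0$ is an equilibrium. We assume the following.
\begin{itemize}
\item[(H.4)] There is a smooth symmetric matrix $S(f)$, with $S(0)=I$, such that every $S(f)A_j(f)$ is symmetric. The matrix $B(\xi)=\sum B_{jl}(0)\xi_j\xi_l$ satisfies $B(\xi)+B(\xi)^*>0$ for $\xi\neq0$.
\end{itemize}
After an affine change of unknowns, every symmetric hyperbolic-parabolic system in the normal form of Kawashima and Shizuta~\cite{KS} has this form near a constant equilibrium. The rays are those of $a(\xi)=\sum\xi_jA_j(0)$.

\begin{theorem}\label{th:nl}
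Assume \textup{(H.4)}. Let $\omega\subset\T^n$ be open and nonempty, let $T>T^*(\omega)$, and let $s>n/2+2$ be an integer. There exist $\delta,C>0$ with the following property. If $\|f_0\|_{H^s}\leq\delta$, there is a control $u$ supported in $[0,T]\times\omega$ for which \eqref{NL} has a solution
\[
f\in L^\infty(0,T;H^s)\cap W^{1,\infty}(0,T;H^{s-2}),\qquad f_2\in L^2(0,T;H^{s+1}),
\]
that satisfies $f(T)=0$ and $\|f\|_{L^\infty(0,T;H^s)}+\|u\|_{L^\infty(0,T;H^s)}\leq C\|f_0\|_{H^s}$.
\end{theorem}

The condition on $(\omega,T)$ involves only the matrices $A_j(0)$. Along a ray, $\lambda$ and $\xi$ are constant, so $\dot x$ stays in a fixed convex set $W(\lambda,\xi)$. Let $v_*$ be the infimum of the distances from $0$ to these sets.

\begin{corollary}\label{cor:bd}
Assume \textup{(H.4)} and $v_*>0$. Let $O\subset\R^n$ be a smooth bounded domain, $T>\operatorname{diam}(O)/v_*$, and let $s$ be as above. Every small $f_0\in H^s(O)$ is the initial value of a solution of \eqref{NL} in $(0,T)\times O$, with $u=0$, such that $f(T)=0$. The traces of this solution serve as boundary controls.
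\end{corollary}

Indeed, after a dilation we may embed $\overline O$ in $\T^n$. We extend $f_0$ and apply Theorem~\ref{th:nl} with $\omega=\T^n\setminus\overline O$, for which $T^*(\omega)\leq\operatorname{diam}(O)/v_*$.

Several questions are not settled here. We do not treat the time $T=\Th$, nor the grazing rays that may separate $T^*(\overline\omega)$ from $T^*(\omega)$. With variable coefficients, the Fattorini--Hautus test remains to be checked on each system. Theorem~\ref{th:nl} concerns constant equilibria and uses a control in every equation.

\subsection{Organization of the article}

Section~\ref{sec:prel} contains the well-posedness, a decoupling result and the duality arguments. The negative results are proved in Section~\ref{sec:neg}. Section~\ref{sec:pos} establishes the backward estimate and the positive part of Theorem~\ref{th:lin}. Section~\ref{sec:geom} completes the proof of Theorem~\ref{th:geom}, and Section~\ref{sec:nl} proves Theorem~\ref{th:nl}.

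\subsection{Bibliographical comments}

\subsubsection{Parabolic-transport systems}

The closest work is~\cite{BKL}, continued by Koenig and Lissy~\cite{KL} for underactuated systems. Both use an exact splitting of the Fourier modes on the circle. We borrow this splitting in case (H.3b). Case (H.3a) calls for another method, because the hyperbolic and parabolic parts of the spectrum need not be separated by a gap.

Chaves-Silva, Rosier and Zuazua~\cite{CRZ} treat a heat equation coupled with an ordinary differential equation, with a moving control. They use Carleman estimates with a common weight for both equations, an idea that goes back to Albano and Tataru~\cite{AT}. Such a weight imposes geometric restrictions. Our weight only has to increase in time, and it carries no geometric information on the hyperbolic block.

\subsubsection{Wave-parabolic systems}

Lebeau and Zuazua~\cite{LZ} controlled a wave-heat system under the geometric condition of~\cite{BLR}, by decomposing it along the eigenfunctions of the Laplacian. The comparison with a reduced hyperbolic system was introduced for thermoelasticity by Henry, Lopes and Perissinotto~\cite{HLP}. Zuazua~\cite{Zua} used it to control the displacement exactly and the temperature approximately. Proposition~\ref{prop:dec} is a general form of this comparison. Theorem~\ref{th:lin} shows that it is enough for the null-controllability of the whole state.

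\subsubsection{Compressible fluids}

Local exact boundary controllability to constant states with nonzero velocity $\bar v$ is known for the compressible Navier--Stokes equations~\cite{EGGP,EGG,Mol}. See also~\cite{Tao} for magnetohydrodynamics. For Navier--Stokes, the hyperbolic block is the single equation of the density and the rays are the lines $x+t\bar v$. Theorem~\ref{th:nl} applies to every $\omega$ that all these lines meet within a time less than $T$.

A model with several wave speeds is the heat-conducting inviscid gas
\[
\partial_t\varrho+\dv(\varrho v)=0,\quad
\varrho(\partial_tv+v\cdot\nabla v)+\nabla p(\varrho,\theta)=0,\quad
\varrho c_V(\partial_t\theta+v\cdot\nabla\theta)+\theta\,\partial_\theta p\dv v=\Delta\theta.
\]
Near a constant state $(\bar\varrho,\bar v,\bar\theta)$, the hyperbolic unknown is $(\varrho,v)$. For $n\geq2$ the rays have velocities $\bar v$ and $\bar v\pm c\,\xi/|\xi|$, where $c^2=\partial_\varrho p>0$. Corollary~\ref{cor:bd} applies whenever $|\bar v|\notin\{0,c\}$. Here $c$ is the isothermal speed of sound, not the adiabatic one. For purely hyperbolic quasilinear systems in one dimension, see~\cite{LiRao,ACO}.

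\subsubsection{Tools}

For non-diagonalizable diffusion matrices, parabolic Carleman estimates restrict the size of the Jordan blocks~\cite{FGT}, while spectral methods require matrices independent of $x$~\cite{LisZ,ALL}. In Section~\ref{sec:var} we apply an elliptic Carleman estimate to all the time derivatives of a Gevrey average of the solution. Gevrey functions of time are classical in the flatness approach~\cite{MRR}.

The compactness-uniqueness argument follows~\cite{BLR,DO,KL}; Olive~\cite{Oli} has given an abstract version for null-controllability. Rays defined by differential inclusions go back to Ivrii~\cite{Ivr}. The propagation of the support of a measure along a non-smooth field is used in~\cite{BDL}. The time weights of Section~\ref{sec:nl} come from the source term method of Liu, Takahashi and Tucsnak~\cite{LTT}. That method does not suffice here, because the quasilinear hyperbolic term loses a derivative.

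\section{Preliminary results}\label{sec:prel}

We write $\|\cdot\|$ for the norm of $L^2(\Omega)$, and we set $V=H^1_0(\Omega)^{d_2}$, with dual $V'$. The positive constants $C,c$ may change from line to line.

\subsection{Resolvent estimate and well-posedness}\label{sec:wp}

In case (H.3a), the matrix $\Sigma(x)=\int_0^\infty e^{-tD(x)^*}e^{-tD(x)}\dd t$ satisfies $D^*\Sigma+\Sigma D=I$. Taking $\Sigma^{1/2}f_2$ as the new unknown preserves the hypotheses and $\cH$, and yields $D+D^*>0$. So G\aa rding's inequality holds in both cases of (H.3). Next, multiplying the unknown by $e^{-\kappa t}$ adds $\kappa$ to $\cA$ and $\cD$. In the linear estimates we may therefore assume that
\begin{equation}\label{coer}
\Re\langle\cD v,v\rangle\geq c\|v\|_V^2\quad(v\in V),\qquad \cH=\cA-C_{12}\cD^{-1}C_{21}.
\end{equation}
The operators $C_{12}\colon V\to L^2$ and $C_{21}\colon L^2\to V'$ are bounded. The domain of $\cL$ is the set of $f\in D(\cA)\times V$ such that $\cD f_2+C_{21}f_1\in L^2$.

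\begin{lemma}\label{lem:res}
There exist $r_0,N\geq1$ such that $(z+\cL)^{-1}$ exists and is uniformly bounded on
\[
\mathcal R=\{\Re z\geq r_0\}\cup\{\Re z\leq-r_0,\ |\Im z|\geq N|\Re z|\}.
\]
\end{lemma}

\begin{proof}
By \eqref{coer}, the numerical range of $\cD$ lies in a sector of half-angle less than $\pi/2$ around the positive axis. So, for $N$ large,
\begin{equation}\label{sector}
|\langle(z+\cD)v,v\rangle|\geq c\big(\|v\|_V^2+|z|\|v\|^2\big)\quad\text{if }\Re z\geq0\text{ or }|\Im z|\geq N|\Re z|.
\end{equation}
By the Lax--Milgram theorem, $(z+\cD)^{-1}\colon V'\to V$ is uniformly bounded for these $z$. Moreover, $\|(z+\cA)^{-1}\|\leq2/r_0$ when $|\Re z|\geq r_0\geq2\|K\|_\infty$. For $r_0$ large, the Schur complement $z+\cD-C_{21}(z+\cA)^{-1}C_{12}\colon V\to V'$ thus has a uniformly bounded inverse on $\mathcal R$.
\end{proof}

Since $\Re\langle\cL f,f\rangle\geq c\|f_2\|_V^2-C\|f_1\|^2$, the Lumer--Phillips theorem shows that $-\cL$ generates a strongly continuous semigroup. The same inequality shows that $g(t)=e^{-t\cL}g(0)$ satisfies $\|g_2\|_{L^2(0,T;V)}\leq C\|g(0)\|$.

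\subsection{Decoupling up to compact operators}

\begin{lemma}\label{lem:slave}
Let $I$ be a bounded open interval. Assume that $g_1^k\wto0$ in $L^2(I;L^2)\cap H^1(I;H^{-1})$, that $g_2^k\wto0$ in $L^2(I;V)$, and that $\partial_tg_2^k+\cD g_2^k+C_{21}g_1^k\to0$ in $L^2(I;V')$. Then $g_2^k\to0$ in $L^2(I;L^2)$, and
\[
r^k:=g_2^k+\cD^{-1}C_{21}g_1^k\longrightarrow0\quad\text{in }L^2_\loc(I;V).
\]
\end{lemma}

\begin{proof}
The first claim is the Aubin--Lions lemma. For $\tau\in\R$, let $R_\tau=(i\tau+\cD)^{-1}$. By \eqref{sector}, $R_\tau$ and $R_\tau^*$ have norm $O(1)$ from $V'$ to $V$ and norm $O(\langle\tau\rangle^{-1/2})$ from $V'$ to $L^2$.

Let $\psi\in V$ and $w=R_\tau^*\psi$. From $\cD^*w=R_\tau^*\cD^*\psi$, $i\tau w=\cD^*w-\psi$ and elliptic regularity, we get
\[
\langle\tau\rangle\|w\|_{H^1}+\langle\tau\rangle^{1/2}\|w\|_{H^2}\leq C\|\psi\|_V.
\]
By interpolation, $\|C_{21}^*w\|_{H^{1/4}}\leq C\langle\tau\rangle^{-7/8}\|\psi\|_V$. Since $H^{1/4}=H^{1/4}_0$, duality gives
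\begin{equation}\label{frac}
\|R_\tau C_{21}y\|_{V'}\leq C\langle\tau\rangle^{-7/8}\|y\|_{H^{-1/4}}.
\end{equation}

Let $\eta\in C_c^\infty(I)$ and $y^k=\eta g_1^k$. Then $(\partial_t+\cD)(\eta g_2^k)=-C_{21}y^k+e^k$, where $e^k\to0$ in $L^2(\R;V')$. The Fourier transform in time gives
\[
\widehat{\eta r^k}=R_\tau\widehat{e^k}+i\tau\cD^{-1}R_\tau C_{21}\widehat{y^k}.
\]
By \eqref{frac}, it remains to see that $y^k\to0$ in $H^{1/8}(\R;H^{-1/4})$. By interpolation, $y^k\wto0$ in $H^{3/16}(\R;H^{-3/16})$. The supports lie in a fixed compact interval, so Rellich's theorem concludes.
\end{proof}

\begin{prop}\label{prop:dec}
Let $g^k(t)=e^{-t\cL}g^k(0)$ with $g^k(0)\wto0$, and let $T>0$. Then
\[
\|g_2^k\|_{L^2((0,T)\times\Omega)}+\|g_2^k(T)\|+\sup_{0\leq t\leq T}\|g_1^k(t)-e^{-t\cH}g_1^k(0)\|\longrightarrow0.
\]
\end{prop}

\begin{proof}
Lemma~\ref{lem:slave} applies on $(0,T)$ and handles the first term. The energy estimate for the parabolic equation gives $\|g_2^k(T)\|^2\leq\|g_2^k(t)\|^2+C(T-t)$. Averaging over $t\in(T-\epsilon,T)$ handles the second term. Finally, $(\partial_t+\cH)g_1^k=-C_{12}r^k$. The sequence $r^k$ is bounded in $L^2(0,T;V)$ and tends to $0$ locally, hence in $L^1(0,T;V)$. Duhamel's formula handles the third term.
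\end{proof}

\subsection{Adjoint system and duality}

The adjoint $\cL^*$ has the same form as $\cL$, with $(\cA,\cD,C_{12},C_{21})$ replaced by $(\cA^*,\cD^*,C_{21}^*,C_{12}^*)$. It satisfies (H.1)--(H.3), and its reduced operator is $\cH^*$. Everything proved for $\cL$ therefore applies to $\cL^*$.

Let $\Pi_E$ be the orthogonal projection on a closed subspace $E$. By~\cite[Lemma~2.48]{Cor}, all the states of $E$ are null-controllable in time $T$ if and only if the solutions of $\partial_tg+\cL^*g=0$ satisfy
\begin{equation}\label{obs}
\|\Pi_Eg(T)\|\leq C\|\cO g\|_{L^2(0,T)}.
\end{equation}
By Peetre's lemma~\cite{Pee}, the reachable set of \eqref{Red} in time $T$ has finite codimension if and only if
\begin{equation}\label{CT}\tag{$\mathrm C_T$}
h_0^k\wto0\ \text{ and }\ \cB^*e^{-t\cH^*}h_0^k\to0\text{ in }L^2(0,T;U)\quad\Longrightarrow\quad h_0^k\to0.
\end{equation}

\section{Lack of null-controllability in small time}\label{sec:neg}

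\begin{proof}[Proof of Theorem~\ref{th:lin}, item 1]
Assume that \eqref{Sys} is null-controllable in time $T$, and let $h_0^k$ be as in the premise of \eqref{CT}. Set $g^k(t)=e^{-t\cL^*}(h_0^k,0)$. By Proposition~\ref{prop:dec}, $\cO g^k\to0$ in $L^2(0,T)$. So $g^k(T)\to0$ by \eqref{obs}, and Proposition~\ref{prop:dec} gives $e^{-T\cH^*}h_0^k\to0$. This operator is invertible, hence \eqref{CT} holds and $T\geq\Th$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:geom}, item 2]
On a closed manifold, $\cH-\cA_0$ is a pseudodifferential operator of order $0$. Passing to $\cH^*$ only reverses the rays, so we argue with $\cH$.

\step{Step 1: Separation of the characteristics.} We follow~\cite{Tay75}. Let $\pi_j$ be the eigenprojection of $a$ for $\lambda_j$. Choose $\Pi_j$ of order $0$ with principal symbol $\pi_j$. Replacing it by $3\Pi_j^2-2\Pi_j^3$, we may assume that $\Pi_j^2-\Pi_j$ has order $-2$. The principal symbol $c$ of $[\cH,\Pi_j]$ then satisfies $c=c\pi_j+\pi_jc$, so it is off-diagonal with respect to $\pi_j$. Hence $c=-[ia,e]$ for an off-diagonal symbol $e$ of order $-1$. After adding $\Op(e)$ to $\Pi_j$, the commutator $[\cH,\Pi_j]$ has order $-1$, and $\Pi_j^2-\Pi_j$ still has order $-2$.

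Let $R_j=(\cH-i\Op(\lambda_j))\Pi_j$, which has order $0$. If $h=e^{-t\cH}h(0)$, then $(\partial_t+i\Op(\lambda_j)+R_j)\Pi_jh$ is the image of $h$ by an operator of order $-1$. Let $b_t$ be a scalar symbol of order $0$ transported by the flow of $\lambda_j$. Then $\Op(b_t)$ commutes with $\partial_t+i\Op(\lambda_j)+R_j$ modulo order $-1$. For solutions with $h^k(0)\wto0$, the energy estimate gives
\begin{equation}\label{egorov}
\sup_{0\leq t\leq T}\|\Op(b_t)\Pi_jh^k(t)\|\leq C\|\Op(b_0)\Pi_jh^k(0)\|+o(1).
\end{equation}

\step{Step 2: Concentration on a ray.} Let $T<T^*(\overline\omega)$. Some ray of some $\lambda_j$, issued from $(x_0,\xi_0)$, avoids $\overline\omega$ during $[0,T]$. In a chart, take
\[
h^k(0)=k^{n/4}\psi\big(\sqrt k(x-x_0)\big)e^{ikx\cdot\xi_0}v_0,
\]
where $\psi\in C_c^\infty\setminus\{0\}$ and $v_0\neq0$ is in the range of $\pi_j(x_0,\xi_0)$. These data tend to $0$ weakly but not strongly.

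For $l\neq j$, \eqref{egorov} with $b=1$ gives $\Pi_lh^k\to0$. For $l=j$, choose $b_0$ equal to $0$ at $(x_0,\xi_0)$ and to $1$ outside a small conic neighborhood of this point. Then $b_t=1$ above a neighborhood of $\overline\omega$ for $t\in[0,T]$, and \eqref{egorov} gives $\Pi_jh^k\to0$ in $L^2((0,T)\times\omega)$. Since $I-\sum_l\Pi_l$ is compact, \eqref{CT} fails.
\end{proof}

\section{Null-controllability after the critical time}\label{sec:pos}

\subsection{Strategy}

The parabolic high frequencies are handled by the following backward estimate. It holds for arbitrarily small $T$ and $\omega_0$.

\begin{prop}\label{prop:back}
Let $0<t_0<T$. There exists $C>0$ such that every solution $g(t)=e^{-t\cL}g(0)$ satisfies
\[
\|g(t_0)\|\leq C\big(\|g_2\|_{L^2((0,T)\times\omega_0)}+\|g(T)\|\big).
\]
\end{prop}

This estimate provides bounds on adjoint solutions at all positive times. The reduced system then turns these bounds into compactness. We admit Proposition~\ref{prop:back} in Section~\ref{sec:low}, and we prove it in Sections~\ref{sec:var} and~\ref{sec:const}.

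\subsection{Compactness and low frequencies}\label{sec:low}

We prove item 2 of Theorem~\ref{th:lin}. Fix $T'$ with $\Th<T'<T$, so that $(\mathrm C_{T'})$ holds. Let $\mathcal S$ be the space of functions $g\colon(0,\infty)\to L^2(\Omega)^d$ such that $g(t)=e^{-(t-t')\cL^*}g(t')$ for $t\geq t'>0$. Nothing is required at $t=0$. By translation, Proposition~\ref{prop:back} applies to the elements of $\mathcal S$.

\step{Step 1: Let $\theta>T'$, and let $g^k\in\mathcal S$ be such that $g^k(\theta)$ is bounded and $\cO g^k\to0$ in $L^2(0,\theta)$. We prove that a subsequence converges strongly at every positive time to some $g\in\mathcal S$, with $\cO g=0$ on $(0,\theta)$.}
By Proposition~\ref{prop:back}, $g^k(t)$ is bounded for each $t>0$. A diagonal extraction gives a weak limit $g\in\mathcal S$ with $\cO g=0$ on $(0,\theta)$. Subtracting it, we assume $g=0$. Let $0<\epsilon<\theta-T'$. Proposition~\ref{prop:dec}, used from time $\epsilon/2$, gives $g_2^k(\epsilon)\to0$. Used from time $\epsilon$, it gives $\cB^*e^{-t\cH^*}g_1^k(\epsilon)\to0$ in $L^2(0,T';U)$. So $g_1^k(\epsilon)\to0$ by $(\mathrm C_{T'})$.

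\step{Step 2: Let $\cN_\theta=\{g\in\mathcal S;\ \cO g=0\text{ on }(0,\theta)\}$. We prove that $\cN$ has finite dimension and that}
\begin{equation}\label{NT}
\cN_T=\{t\mapsto e^{-t\cL^*}g_0;\ g_0\in\cN\}.
\end{equation}
By Proposition~\ref{prop:back}, $\|g(\theta)\|$ is a norm on $\cN_\theta$. For $\theta>T'$ its unit ball is compact by Step 1, so $\cN_\theta$ has finite dimension. These spaces decrease with $\theta$. Hence $\cN_{\theta_1}=\cN_{\theta_2}$ for some $T'<\theta_1<\theta_2<T$.

It follows that $\cN_{\theta_1}$ is stable under the translations $g\mapsto g(\cdot+t)$ for $0\leq t\leq\theta_2-\theta_1$, hence for all $t\geq0$. So its elements satisfy $\cO g=0$ on $(0,\infty)$. The translations form a continuous semigroup on a finite-dimensional space, and thus extend to a group. Each $g\in\cN_{\theta_1}$ therefore has a limit $g_0$ at $t=0$, and $g_0\in\cN$. This proves \eqref{NT}.

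\step{Step 3: Conclusion.}
The operator $e^{-T\cL^*}$ is a bijection of $\cN$, so by duality every null-controllable state is orthogonal to $\cN$. Conversely, suppose that \eqref{obs} fails for $E=\cN^\perp$. After subtracting elements of $\cN_T$, we obtain solutions with $g^k(T)\perp\cN$, $\|g^k(T)\|=1$ and $\cO g^k\to0$ in $L^2(0,T)$. Step 1 gives $g\in\cN_T$ with $g(T)\perp\cN$ and $\|g(T)\|=1$. This contradicts \eqref{NT}.

Finally, $\cN$ is finite-dimensional and invariant, so it contains an eigenfunction of $\cL^*$ unless it is $\{0\}$. Conversely, an eigenfunction with $\cO\varphi=0$ belongs to $\cN$. \qed

\subsection{The backward estimate with variable coefficients}\label{sec:var}

Here we assume (H.3a). We write $\cE=\|g_2\|_{L^2((0,T)\times\omega_0)}+\|g(T)\|$.

\subsubsection{An elliptic Carleman estimate}

We use the following global estimate~\cite{FI,LLR}. There is a function $\phi\geq0$ in $C^\infty(\overline\Omega)$ such that, for all large $\nu$ and all $v\in H^2\cap H^1_0(\Omega)$,
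\begin{equation}\label{carl0}
\nu^{3/2}\|e^{\nu\phi}v\|+\nu^{1/2}\|e^{\nu\phi}\nabla v\|\leq C\big(\|e^{\nu\phi}\Delta v\|+\nu^{3/2}\|e^{\nu\phi}v\|_{L^2(\omega_0)}\big).
\end{equation}
We need a version with a source in $H^{-1}$, in the spirit of~\cite{IP}. If $v\in H^1_0(\Omega)$ and $-\Delta v=F_0+\dv F$, then
\begin{equation}\label{carl}
\nu^{3/2}\|e^{\nu\phi}v\|+\nu^{1/2}\|e^{\nu\phi}\nabla v\|\leq C\big(\|e^{\nu\phi}F_0\|+\nu\|e^{\nu\phi}F\|\big)+e^{C\nu}\|v\|_{L^2(\omega_0)}.
\end{equation}
To see this, solve $(-\Delta+M\nu^2)y=\dv F$ in $H^1_0(\Omega)$, where $M$ is large in terms of $\|\nabla\phi\|_\infty$. Multiplying by $e^{2\nu\phi}\overline y$ gives $\|e^{\nu\phi}\nabla y\|+\nu\|e^{\nu\phi}y\|\leq C\|e^{\nu\phi}F\|$. Then apply \eqref{carl0} to $v-y$, which satisfies $-\Delta(v-y)=F_0+M\nu^2y$.

\subsubsection{Gevrey averages of the solution}

For $\chi\in C_c^\infty(0,T+2)$, we set $|\chi|_*=\sup_{j\geq0}\|\chi^{(j)}\|_\infty/(j!)^{4/3}$.

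\begin{lemma}\label{lem:gev}
If $|\chi|_*<\infty$, then $\big\|\int\chi(t)g(t)\dd t\big\|\leq C|\chi|_*\,\cE$.
\end{lemma}

\begin{proof}
The function $G(t)=\int\chi(r)g(t+r)\dd r$ is smooth with values in $D(\cL)$. All its time derivatives solve $\partial_tG+\cL G=0$. Since $\|g(t)\|\leq C\|g(T)\|$ for $T\leq t\leq2T+2$, moving the derivatives onto $\chi$ gives
\begin{gather}
\sup_{[0,T]}\|\partial_t^jG_2\|_{L^2(\omega_0)}+\|\partial_t^jG(T)\|\leq C(j!)^{4/3}|\chi|_*\,\cE,\label{gev1}\\
\sup_{[0,T]}\|\partial_t^jG\|\leq C(j!)^{4/3}|\chi|_*\|g(0)\|.\label{gev2}
\end{gather}
The commutator $[\cA,\phi]$ is a bounded matrix-valued function. We set
\[
b=1+\|K\|_\infty+\|[\cA,\phi]\|_\infty,\qquad [v]_\nu=\sup_{0\leq t\leq T}\|e^{\nu(\phi+bt)}v(t)\|.
\]

\step{Step 1: Hyperbolic component.} For $\nu\geq1$, the function $y=e^{\nu(\phi+bt)}G_1$ takes its values in $D(\cA)$ and solves
\[
\partial_ty+\cA y=\nu(b+[\cA,\phi])y-e^{\nu(\phi+bt)}C_{12}G_2.
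\]
Since $\cA_0$ is skew-adjoint, $\frac{\mathrm d}{\mathrm dt}\|y\|\geq\nu\|y\|-[C_{12}G_2]_\nu$. Integrating backward from $T$, we get
\begin{equation}\label{hypw}
[G_1]_\nu\leq C\nu^{-1}\big([\nabla G_2]_\nu+[G_2]_\nu\big)+e^{C\nu}\|G(T)\|.
\end{equation}

\step{Step 2: Parabolic component.} Multiply the second equation by $D^{-1}$. At each time, it takes the form $-\Delta G_2=F_0+\dv F$ with
\[
|F|\leq C|G_1|,\qquad|F_0|\leq C\big(|\partial_tG_2|+|\nabla G_2|+|G|\big).
\]
We apply \eqref{carl}, insert \eqref{hypw}, and absorb the lower order terms. For $\nu\geq\nu_1\geq1$, this bounds $\nu^{3/2}[G_2]_\nu+\nu^{1/2}[\nabla G_2]_\nu$ by the right-hand side of \eqref{iter} below. Using \eqref{hypw} once more, we obtain
\begin{equation}\label{iter}
\nu^{3/2}[G]_\nu\leq C[\partial_tG]_\nu+e^{C\nu}\Big(\sup_{[0,T]}\|G_2\|_{L^2(\omega_0)}+\|G(T)\|\Big).
\end{equation}

\step{Step 3: Iteration.} Let $x_j=[\partial_t^jG]_{\nu_1+j}$. We apply \eqref{iter} to $\partial_t^jG$ with $\nu=\nu_1+j$, and we use \eqref{gev1} and $[\,\cdot\,]_\nu\leq[\,\cdot\,]_{\nu+1}$. With $C$ independent of $j$, this gives
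\[
x_j\leq C(j+1)^{-3/2}x_{j+1}+C^{j+1}(j!)^{4/3}|\chi|_*\,\cE.
\]
Hence, for every $J$,
\[
\|G(0)\|\leq x_0\leq C^J(J!)^{-3/2}x_J+|\chi|_*\,\cE\sum_{j\geq0}C^{2j+1}(j!)^{-1/6}.
\]
The series converges. By \eqref{gev2}, the first term tends to $0$ as $J\to\infty$.
\end{proof}

\subsubsection{From averages to a fixed time}

We now prove Proposition~\ref{prop:back} in case (H.3a). By density, we may assume that $g$ is smooth in time. Let $\epsilon=t_0/3$. Choose $\eta\in C_c^\infty(0,T+2)$, of Gevrey order $5/4$ and equal to $1$ on $[\epsilon,T+1]$. Write $\eta'=\eta_1+\eta_2$, with $\eta_1$ supported in $(0,\epsilon]$ and $\eta_2$ in $[T+1,T+2)$. The entire functions
\[
v(z)=\int e^{-zt}\eta(t)g(t)\dd t,\qquad F_l(z)=\int e^{-zt}\eta_l(t)g(t)\dd t
\]
satisfy $(z+\cL)v=F_1+F_2$.

The $j$-th derivatives of $\eta$ and $\eta_1$ are bounded by $C2^{-j}(j!)^{4/3}$. We also have $|z|^j\leq2^{-j}(j!)^{4/3}e^{C|z|^{3/4}}$. Leibniz's formula and Lemma~\ref{lem:gev} then give
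\begin{equation}\label{F1}
\|F_1(z)\|\leq C\cE e^{\epsilon|\Re z|+C|z|^{3/4}},\qquad\|v(z)\|\leq C\cE\ \text{ for $z$ in a fixed compact set}.
\end{equation}
For $t\in(2\epsilon,T)$, we have
\[
g(t)=\frac1{2i\pi}\int_{\Re z=-r_0}e^{zt}v(z)\dd z.
\]
The part $|\Im z|\leq Nr_0$ of this integral is $O(\cE)$ by \eqref{F1}. On the two remaining half-lines, $v=(z+\cL)^{-1}F_1+(z+\cL)^{-1}F_2$ by Lemma~\ref{lem:res}.

By Plancherel's theorem, the contribution of $F_2$ is bounded in $L^2(2\epsilon,T;L^2)$ by $C\|\eta_2g\|_{L^2(\R;L^2)}\leq C\|g(T)\|$.

For $F_1$, we turn the two half-lines inside $\mathcal R$ onto the half-lines $\{|\Im z|=N|\Re z|,\ \Re z\leq-r_0\}$. This is allowed because $g$ is smooth, so that $F_1(z)=O(|z|^{-2}e^{\epsilon|\Re z|})$. On the new contour, \eqref{F1} bounds the integrand by $C\cE e^{-\epsilon|\Re z|+C|z|^{3/4}}$, which is integrable.

Altogether, $\|g\|_{L^2(2\epsilon,T;L^2)}\leq C\cE$. We conclude with $\|g(t_0)\|\leq C\|g(t)\|$ for $2\epsilon<t<t_0$. \qed

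\subsection{The backward estimate with constant coefficients}\label{sec:const}

Under (H.3b) we prove a stronger statement, which is needed in Section~\ref{sec:nl}. We write $\|\cdot\|_\sigma$ for the norm of $H^\sigma(\T^n)$. The semigroup acts on all these spaces.

\begin{prop}\label{prop:cost}
Assume \textup{(H.3b)}. Let $\sigma\geq0$, $T>0$ and $\chi\in C^\infty(\T^n)\setminus\{0\}$. There exists $C>0$ such that, for $0<t\leq T_1\leq T$, every solution $g(t)=e^{-t\cL}g(0)$ satisfies
\[
\|g(t)\|_{-\sigma}\leq Ce^{C/t}\big(\|\chi g_2\|_{L^1(0,t;H^{-\sigma})}+\|g(T_1)\|_{-\sigma}\big).
\]
\end{prop}

\begin{proof}
\step{Step 1: Splitting of the Fourier modes, as in~\cite{BKL}.} The full symbol of $\cL$ satisfies
\[
|\xi|^{-2}\cL(\xi)=\operatorname{diag}\big(0,B(\xi/|\xi|)\big)+O(1/|\xi|).
\]
For $|\xi|>N_0$, the spectral projection on the eigenvalues close to $0$ is thus $\operatorname{diag}(I,0)+O(1/|\xi|)$. Its range is a graph $\{g_2=W^{\mathrm h}g_1\}$ and its kernel is a graph $\{g_1=W^{\mathrm p}g_2\}$, with $W^{\mathrm h},W^{\mathrm p}=O(1/|\xi|)$.

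On the first graph, $g_1$ evolves according to the matrix $\cA(\xi)+C_{12}(\xi)W^{\mathrm h}$, whose Hermitian part is bounded. On the second, $g_2$ evolves according to $\cD(\xi)+C_{21}(\xi)W^{\mathrm p}$, whose Hermitian part is at least $c|\xi|^2$ if $N_0$ is large. Write $g=g^{\mathrm h}+g^{\mathrm p}$ accordingly, putting the modes $|\xi|\leq N_0$ into $g^{\mathrm h}$. With $v=g_2^{\mathrm p}$ and $0\leq t'\leq t\leq T_1$, we have
\[
\|g^{\mathrm h}(t)\|_{-\sigma}\leq C\|g(T_1)\|_{-\sigma},\qquad
\|g^{\mathrm p}(t)\|_{-\sigma}\leq C\|v(t)\|_{-\sigma},\qquad
|\hat v(t,\xi)|\leq e^{-c|\xi|^2(t-t')}|\hat v(t',\xi)|.
\]
It is therefore enough to prove $\|v(t)\|_{-\sigma}\leq Ce^{C/t}\|\chi v\|_{L^1(0,t;H^{-\sigma})}$.

\step{Step 2: Lebeau--Robbiano iteration, in the form of~\cite{Mil}.} Trigonometric polynomials $P$ of degree at most $N\geq1$ satisfy the spectral inequality $\|P\|\leq Ce^{CN}\|\chi P\|$; see~\cite{LR,LZ}. Since $\|\chi P\|^2\leq CN^\sigma\|\chi P\|_{-\sigma}\|P\|$, they also satisfy $\|P\|\leq Ce^{CN}\|\chi P\|_{-\sigma}$. Apply this to the frequencies $|\xi|\leq N$ of $v(r)$, and average over $r\in(3t/4,t)$. With $N=\Gamma/t$ and $\Gamma\geq T$, we get
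\[
\|v(t)\|_{-\sigma}\leq e^{C_1\Gamma/t}\big(\|\chi v\|_{L^1(0,t;H^{-\sigma})}+e^{-c\Gamma^2/(4t)}\|v(t/2)\|_{-\sigma}\big),
\]
where $C_1$ does not depend on $\Gamma$. For $\Gamma$ large, the bounded function $\psi(t)=e^{-C_1\Gamma/t}\|v(t)\|_{-\sigma}$ satisfies $\psi(t)\leq\|\chi v\|_{L^1(0,t;H^{-\sigma})}+\frac12\psi(t/2)$. Iterating this inequality ends the proof.
\end{proof}

\section{The geometric control condition}\label{sec:geom}

In this section $\partial\Omega=\emptyset$. The next result allows small Lipschitz perturbations of the principal part. They are used only on $\T^n$; on other manifolds, take $b_j^k=0$.

\begin{prop}\label{prop:hyp}
Let $I$ be a bounded open interval with $|I|>T^*(\omega)$. Let $b_j^k$ be Hermitian matrices that tend to $0$ in $W^{1,\infty}(I\times\Omega)$. Assume that $h^k\wto0$ in $L^2(I\times\Omega)$, that $h^k\to0$ in $L^2_\loc(I\times\omega)$, and that
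\[
\Big(\partial_t+\cH+\sum_jb_j^k\partial_j\Big)h^k\longrightarrow0\quad\text{in }L^2_\loc(I\times\Omega).
\]
Then $h^k\to0$ in $L^2_\loc(I\times\Omega)$.
\end{prop}

\begin{proof}
Let $\mu$ be the microlocal defect measure~\cite{Ger} of a subsequence, on the cosphere bundle of $I\times\Omega$. We write $\mu=Mm$, where $m=\tr\mu$ and $M$ is a nonnegative matrix of trace one. We must show that $m=0$.

\step{Step 1: Localization.} Let $p=\tau+a(x,\xi)$. Since $(\partial_t+\cA_0)h^k\to0$ in $H^{-1}_\loc$, we have $pM=0$ $m$-almost everywhere. In particular, $\xi\neq0$ on $\supp m$. The operator $Q=\cH-\cA_0$ is pseudodifferential of order $0$ in $x$. Near $\supp m$ it therefore acts as a space-time operator, with principal symbol $q(x,\xi)$.

\step{Step 2: Transport identity.} Let $\varphi$ be a real scalar symbol of order $0$, compactly supported in $t\in I$. Let $\Phi$ be a self-adjoint scalar quantization of $\varphi$ with compactly supported kernel. Set $P_k=\partial_t+\cA_0+\sum b_j^k\partial_j$. The operator $P_k+P_k^*$ tends to $0$ in norm. So does $[\Phi,b_j^k\partial_j]$, by Calder\'on's commutator estimate~\cite[\S3.6]{Tay91}: $\|[P,b]\|_{L^2\to L^2}\leq C\|b\|_{W^{1,\infty}}$ for $P$ of order one. Integration by parts, justified by Friedrichs' lemma, gives
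\[
2\Re\langle\Phi P_kh^k,h^k\rangle=\langle[\Phi,\partial_t+\cA_0]h^k,h^k\rangle+o(1).
\]
Since $P_kh^k=-Qh^k+o(1)$, we obtain in the limit
\[
\int\tr(\{p,\varphi\}M)\dd m=2\int\varphi\Re\tr(qM)\dd m.
\]

\step{Step 3: The support contains a ray.} For $z\in\supp m$, let $F(z)$ be the convex hull of the Hamiltonian vectors at $z$ of the functions $\langle p(\cdot)v,v\rangle$, where $v\in\ker p(z)$ and $|v|=1$. By homogeneity, these vectors descend to the cosphere bundle. The map $F$ is upper semicontinuous. Diagonalizing $M$ shows that $\tr(\{p,\varphi\}M)=X\varphi$ with $X(z)\in F(z)$. By Step 2, $|\int X\varphi\dd m|\leq C\int|\varphi|\dd m$.

By Lemma~\ref{lem:supp} in the appendix, every point of $\supp m$ lies on a solution of $\dot z\in F(z)$ contained in $\supp m$. Since $\dot t=1$ and $\Omega$ is compact, this solution extends to all $t\in I$. Its lift to the cotangent bundle has $\dot\tau=0$, so it is a ray with $\lambda=-\tau$. This ray meets $\omega$, while $m$ vanishes above $I\times\omega$. Hence $\supp m$ is empty.
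\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:geom}, items 1 and 3]
Let $T>T^*(\omega)$. Proposition~\ref{prop:hyp} for $\cH^*$, with $b_j^k=0$, and the group property give \eqref{CT}. This proves item 1.

Assume now that $\Omega=\T^n$ and that the coefficients are constant. We first note that
\begin{equation}\label{shrink}
T^*(\omega')<T\quad\text{for some open set }\omega'\Subset\omega.
\end{equation}
Indeed, let $T^*(\omega)<T'<T$. The rays on $[0,T']$ with $|\xi|=1$ form a compact set, by Ascoli's theorem and because the sets $W(\lambda,\xi)$ are convex and depend upper semicontinuously on $(\lambda,\xi)$. Each of these rays meets $\omega$, so they all meet one open set $\omega'\Subset\omega$.

Let $\varphi\in\cN$. Its small translates belong to the space $\cN$ associated with $\omega'$, which has finite dimension by Theorem~\ref{th:lin}. The functions $y\mapsto e^{i\xi\cdot y}$ are linearly independent on every ball, so $\varphi$ has finitely many nonzero Fourier coefficients. As $\varphi$ vanishes on $\omega$, it is zero. Thus $\cN=\{0\}$, and Theorem~\ref{th:lin} gives item 3.
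\end{proof}

\section{Quasilinear systems}\label{sec:nl}

Let $\cL$ be the linearization of \eqref{NL} at $0$. It satisfies (H.1), (H.2) and (H.3b). We write \eqref{NL} as $\partial_tf+\cL_ff=\mathcal Q(f)+u1_\omega$, where
\[
\cL_zf=\cL f+\Big(\sum_ja_j\partial_jf_1,\,0\Big),\qquad a_j=A_j(z)-A_j(0),
\]
and $\mathcal Q$ collects the other nonlinear terms. For $z$ small in $H^s$, Moser's estimates give
\begin{equation}\label{moser}
\|\mathcal Q(z)\|_{H^s\times H^{s-1}}\leq C\|z\|_s\big(\|z\|_s+\|z_2\|_{s+1}\big),\qquad\|\mathcal Q(z)\|_{s-2}\leq C\|z\|_s^2.
\end{equation}
By \eqref{shrink}, we can choose open sets $\omega''\Subset\omega'\Subset\omega$ with $T^*(\omega'')<T$. We fix a real function $\chi\in C_c^\infty(\omega)$ equal to $1$ on $\omega'$. We abbreviate $L^p(0,T;H^\sigma)$ to $L^pH^\sigma$.

\subsection{A uniform observability inequality}

\begin{prop}\label{prop:unif}
There exist $\beta,\delta,C>0$ such that the following holds with $\rho(t)=e^{-\beta/t}$. Assume that
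\begin{equation}\label{z}
\|z(t)\|_s\leq\delta\rho(t),\qquad\|\partial_tz(t)\|_{s-2}\leq\delta\qquad\text{for a.e. }t\in(0,T).
\end{equation}
Then every $g\in C^\infty([0,T]\times\T^n)^d$ satisfies
\begin{equation}\label{unif}
\|g(T)\|_{-s}+\|\rho^{3/2}g_1\|_{L^2H^{-s}}+\|\rho^{3/2}g_2\|_{L^2H^{1-s}}\leq C\cE,
\end{equation}
where $G=\partial_tg+\cL_z^*g$ and $\cE=\|\rho\chi g\|_{L^1H^{-s}}+\|\rho G\|_{L^1H^{-s}}$.
\end{prop}

The proof first treats $\cL_z-\cL$ as a source, at the cost of one derivative. Energy estimates then recover this derivative.

\begin{proof}
The statement is unchanged if we multiply $g$ by $e^{-\kappa t}$, so we assume \eqref{coer}.

\step{Step 1: We prove that, for $\beta$ large,}
\begin{equation}\label{weak}
\sup_{0<t\leq T}\rho(t)^{5/4}\|g(t)\|_{-s-1}\leq C\big(\cE+\delta\|\rho^2g_1\|_{L^1H^{-s}}+\|g(T)\|_{-s}\big).
\end{equation}
We have $\partial_tg+\cL^*g=G+(\sum\partial_j(a_j^*g_1),0)$. Multiplication by an $H^s$ function is bounded on $H^{-s}$, so the last term is at most $C\delta\rho\|g_1\|_{-s}$ in $H^{-s-1}$.

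Fix $t$, and let $t_1=9t/10$. On $[t_1,T]$, write $g$ as a free solution plus a Duhamel term. Apply Proposition~\ref{prop:cost}, with $\sigma=s+1$, to the free solution. Since $\rho$ is increasing and $\rho\leq1$, the norm $\|g(t)\|_{-s-1}$ is at most $e^{10C/t}\rho(t_1)^{-1}$ times the right-hand side of \eqref{weak}. Now $\rho(t_1)=\rho(t)^{10/9}$ and $10/9<5/4$, so \eqref{weak} holds for $\beta$ large.

\step{Step 2: Symmetrization.} Let $\Lambda=(1-\Delta)^{1/2}$. The Kato--Ponce estimate~\cite{KP} gives $\|[\Lambda^s,a_j]v\|\leq C\delta\|v\|_{s-1}$. By duality, $\Lambda^{-s}\partial_ja_j^*\Lambda^s-a_j^*\partial_j$ has norm $O(\delta)$ on $L^2$. Set
\[
h_1=S(z)^{-1/2}\Lambda^{-s}g_1,\qquad h_2=\Lambda^{-s}g_2,\qquad b_j=A_j(0)-S(z)^{1/2}A_j(z)S(z)^{-1/2}.
\]
The matrices $b_j$ are symmetric by (H.4). By \eqref{z} and $s>n/2+2$, both $b_j$ and $S(z)^{\pm1/2}-I$ are $O(\delta)$ in $W^{1,\infty}((0,T)\times\T^n)$. Therefore
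\begin{equation}\label{heq}
\partial_th+\cL^*h+\Big(\sum_jb_j\partial_jh_1,\,0\Big)=\widetilde G+R(t)h,
\end{equation}
where $\|\widetilde G\|\leq C\|G\|_{-s}$ and $R(t)$ has norm $O(\delta)$ from $L^2\times H^1$ to $L^2\times H^{-1}$. With constants independent of $\beta$ and of small $\delta$, we deduce
\begin{equation}\label{en}
\begin{aligned}
\Big|\frac{\mathrm d}{\mathrm dt}\|h_1\|^2\Big|&\leq C\|h_1\|^2+C\|h_1\|\|h_2\|_1+2\|h_1\|\|\widetilde G\|,\\
\frac{\mathrm d}{\mathrm dt}\|h_2\|^2+c\|h_2\|_1^2&\leq C\|h_1\|^2+2\|h_2\|\|\widetilde G\|.
\end{aligned}
\end{equation}

\step{Step 3: Recovery of the derivative.} Let $w=\rho^{3/2}$ and $\gamma=w'/w=3\beta/(2t^2)$. Define
\[
X_1=\sup_t\|wh_1\|^2+\int_0^T\gamma\|wh_1\|^2\dd t,\qquad X_2=\sup_t\|wh_2\|^2+\int_0^T\|wh_2\|_1^2\dd t.
\]
Multiply \eqref{en} by $w^2$. Integrate the first inequality backward from $T$, and the second forward from $0$, where $w$ vanishes. For $\beta$ large, and with $C$ independent of $\beta$,
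\[
X_1\leq C\big(\|h(T)\|^2+X_2+\cE^2\big),\qquad
X_2\leq C\Big(\int_0^T\gamma\|wh_2\|^2\dd t+\frac{T^2}\beta X_1+\cE^2\Big).
\]
We now fix $\beta$ so large that the term $\frac{T^2}{\beta}X_1$ can be absorbed. For any $\epsilon>0$,
\[
\gamma\|wh_2\|^2\leq\epsilon\|wh_2\|_1^2+C_\epsilon\gamma^2w^2\|g_2\|_{-s-1}^2,\qquad\gamma w\leq C\rho^{5/4}.
\]
So \eqref{weak} and $\rho^2\leq w$ give $X_1+X_2\leq C(\|g(T)\|_{-s}^2+\cE^2+\delta^2X_1)$. For $\delta$ small, this yields
\begin{equation}\label{X}
X_1+X_2\leq C\big(\|g(T)\|_{-s}^2+\cE^2\big).
\end{equation}

\step{Step 4: We prove that $\|g(T)\|_{-s}\leq C\cE$ for $\delta$ small.} Together with \eqref{X}, this gives \eqref{unif}. If it fails, there are $\delta_k\to0$, functions $z^k$ satisfying \eqref{z} with $\delta_k$, and functions $g^k$ with $\|g^k(T)\|_{-s}=1$ and $\cE_k\to0$. Let $I=(\epsilon,T)$, with $\epsilon>0$ and $T-\epsilon>T^*(\omega'')$. By \eqref{X}, $h^k$ is bounded in $L^\infty(I;L^2)$ and $h_2^k$ is bounded in $L^2(I;H^1)$.

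We first remove the source $\widetilde G^k$, which tends to $0$ in $L^1(I;L^2)$. Solve
\[
\Big(\partial_t+\cA^*+\sum_jb_j^k\partial_j\Big)e_1^k=\widetilde G_1^k,\qquad(\partial_t+\cD^*)e_2^k=\widetilde G_2^k,\qquad e^k(\epsilon)=0.
\]
Then $e^k\to0$ in $L^\infty(I;L^2)$ and $e_2^k\to0$ in $L^2(I;H^1)$. The function $\tilde h^k=h^k-e^k$ solves \eqref{heq} with a right-hand side that tends to $0$ in $L^2(I;L^2\times H^{-1})$. In particular, $\partial_t\tilde h^k$ is bounded in $L^2(I;H^{-1})$.

Let $h$ be the weak limit of a subsequence. The distribution $g=\Lambda^sh$ solves $\partial_tg+\cL^*g=0$ and vanishes on $I\times\omega'$. Its mollifications in $x$ are $L^2$ solutions that vanish on $I\times\omega''$. They are zero by \eqref{NT}, since $\cN=\{0\}$ for $\omega''$ by Theorem~\ref{th:geom}. Hence $h=0$, and $h^k\to0$ in $L^2(I;H^{-1})$ by the Aubin--Lions lemma.

The operator $[\chi,\Lambda^{-s}]\Lambda^s$ has order $-1$, and $\chi g^k\to0$ in $L^1(I;H^{-s})$. So $\chi h^k\to0$ in $L^1(I;L^2)$, and then in $L^2(I;L^2)$ by boundedness. Lemma~\ref{lem:slave} for $\cL^*$ gives $\tilde h_2^k\to0$ in $L^2(I;L^2)$ and
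\[
\Big(\partial_t+\cH^*+\sum_jb_j^k\partial_j\Big)\tilde h_1^k\longrightarrow0\quad\text{in }L^2_\loc(I\times\T^n).
\]
By Proposition~\ref{prop:hyp}, $h^k\to0$ in $L^2_\loc(I\times\T^n)$. So $\|h^k(t_k)\|\to0$ for some $t_k\in I$. By \eqref{en} and Gronwall's lemma, $h^k(T)\to0$, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{th:nl}}

Let $\tilde\rho(t)=\rho(T-t)$. For $\delta>0$, let $Z_\delta$ be the set of real functions $z$ such that
\[
|||z|||:=\|\tilde\rho^{-1}z\|_{L^\infty H^s}+\|\tilde\rho^{-1/2}z_2\|_{L^2H^{s+1}}+\|\partial_tz\|_{L^\infty H^{s-2}}\leq\delta.
\]
This set is convex, and it is compact in $C([0,T];H^{s-1})$ by Ascoli's theorem. Its elements vanish at $t=T$.

\step{Step 1: The linear problem.} Let $\delta$ be small and $z\in Z_\delta$. By \eqref{moser}, $\tilde\rho^{-3/2}\mathcal Q(z)$ has norm at most $C\delta^2$ in $L^2(0,T;H^s\times H^{s-1})$. For smooth $\varphi$, we apply Proposition~\ref{prop:unif} to $g=\varphi(T-\cdot)$ and to $z(T-\cdot)$. This gives
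\[
\Big|\langle f_0,\varphi(0)\rangle+\int_0^T\langle\mathcal Q(z),\varphi\rangle\dd t\Big|
\leq C\big(\|f_0\|_s+\delta^2\big)\big(\|\tilde\rho(-\partial_t+\cL_z^*)\varphi\|_{L^1H^{-s}}+\|\tilde\rho\chi\varphi\|_{L^1H^{-s}}\big).
\]
By the Hahn--Banach theorem, there are real functions $f$ and $v$ such that $\tilde\rho^{-1}f$ and $\tilde\rho^{-1}v$ have norm at most $C(\|f_0\|_s+\delta^2)$ in $L^\infty H^s$, and such that, for every smooth $\varphi$,
\[
\int_0^T\langle f,(-\partial_t+\cL_z^*)\varphi\rangle\dd t-\int_0^T\langle v,\chi\varphi\rangle\dd t=\langle f_0,\varphi(0)\rangle+\int_0^T\langle\mathcal Q(z),\varphi\rangle\dd t.
\]
This is the weak formulation of
\begin{equation}\label{linz}
\partial_tf+\cL_zf=\mathcal Q(z)+\chi v,\qquad f(0)=f_0.
\end{equation}
The equation and \eqref{moser} bound $\partial_tf$ in $L^\infty H^{s-2}$. The function $\tilde\rho^{-1/2}f_2$ solves a parabolic system with constant coefficients, with initial value in $H^s$ and source in $L^2H^{s-1}$. So it is bounded in $L^2H^{s+1}$. Altogether,
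\begin{equation}\label{bound}
|||f|||+\|v\|_{L^\infty H^s}\leq C_0\big(\|f_0\|_s+\delta^2\big).
\end{equation}

\step{Step 2: Fixed point.} We may assume $f_0\neq0$. Take $\delta=2C_0\|f_0\|_s$. If $f_0$ is small, Step 1 applies and the right-hand side of \eqref{bound} is at most $\delta$. For $z\in Z_\delta$, let $\mathcal F(z)$ be the set of $f\in Z_\delta$ that solve \eqref{linz} for some $v$ with $\|v\|_{L^\infty H^s}\leq\delta$. This set is nonempty and convex.

The graph of $\mathcal F$ is closed. Indeed, if $z^k\to z$ and $f^k\to f$ in $C([0,T];H^{s-1})$, then $\mathcal Q(z^k)\to\mathcal Q(z)$ and $\cL_{z^k}f^k\to\cL_zf$ in $C([0,T];L^2)$, and a subsequence of the controls $v^k$ converges weakly-$*$. By the Kakutani--Fan--Glicksberg theorem, there exists $f\in\mathcal F(f)$. It solves \eqref{NL} with $u=\chi v$, it satisfies the stated bounds, and $f(T)=0$. \qed

\appendix

\section{The support of an almost invariant measure}

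\begin{lemma}\label{lem:supp}
Let $m$ be a nonnegative Radon measure on a manifold, and let $Y=\supp m$. Let $F$ be an upper semicontinuous map that assigns to each $z\in Y$ a nonempty compact convex set of tangent vectors at $z$. Let $X$ be a Borel vector field with $X(z)\in F(z)$ for $m$-almost every $z$. Assume that
\[
\Big|\int X\varphi\dd m\Big|\leq C\int\varphi\dd m\qquad\text{for all nonnegative }\varphi\in C_c^\infty.
\]
Then every point of $Y$ is the value at time $0$ of a Lipschitz solution of $\dot z\in F(z)$, defined near time $0$ and contained in $Y$.
\end{lemma}

\begin{proof}
The hypothesis extends to $\varphi\in C_c^1$ and is unchanged if $(X,F)$ is replaced by $(-X,-F)$. So we work in a chart and for positive times. By the viability theorem~\cite[Ch.~4, \S2]{CLSW}, it is enough to check the following condition. If $z_0\in Y$ and $\zeta\cdot(z-z_0)\leq C_0|z-z_0|^2$ for $z\in Y$ near $z_0$, then $\zeta\cdot w\leq0$ for some $w\in F(z_0)$.

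Suppose instead that $\zeta\cdot w>0$ for all $w\in F(z_0)$. Set $\psi(z)=\zeta\cdot(z-z_0)-(C_0+1)|z-z_0|^2$. Let $\varphi$ be $(\psi+\epsilon)_+^2$, multiplied by a fixed cutoff equal to $1$ near $z_0$. On $Y\cap\supp\varphi$ we have $\psi\leq-|z-z_0|^2$, so that $|z-z_0|^2\leq\epsilon$ and $\psi+\epsilon\leq\epsilon$. For $\epsilon$ small, upper semicontinuity gives $X\psi\geq c>0$ there, and hence $X\varphi\geq2c\,\varphi/\epsilon$. Since $\int\varphi\dd m>0$, this contradicts the hypothesis as $\epsilon\to0$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ALL} K.~Agbo Bidi, T.~Liard, P.~Lissy. A Silverman--Meadows-type criterion for the null controllability of time-dependent coupled heat equations with non-diagonalizable diffusion matrices. arXiv:2611.12336.
\bibitem{ACO} F.~Alabau-Boussouira, J.-M.~Coron, G.~Olive. Internal controllability of first order quasi-linear hyperbolic systems with a reduced number of controls. \emph{SIAM J. Control Optim.} 55 (2017).
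\bibitem{AT} P.~Albano, D.~Tataru. Carleman estimates and boundary observability for a coupled parabolic-hyperbolic system. \emph{Electron. J. Differential Equations} (2000), no.~22.
\bibitem{BLR} C.~Bardos, G.~Lebeau, J.~Rauch. Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary. \emph{SIAM J. Control Optim.} 30 (1992).
\bibitem{BKL} K.~Beauchard, A.~Koenig, K.~Le Balc'h. Null-controllability of linear parabolic-transport systems. \emph{J. \'Ec. polytech. Math.} 7 (2020). arXiv:1907.09276.
\bibitem{BDL} N.~Burq, B.~Dehman, J.~Le Rousseau. Measure propagation along a $C^0$-vector field and wave controllability on a rough compact manifold. arXiv:2306.01023.
\bibitem{CRZ} F.~W.~Chaves-Silva, L.~Rosier, E.~Zuazua. Null controllability of a system of viscoelasticity with a moving control. \emph{J. Math. Pures Appl.} 101 (2014).
\bibitem{CLSW} F.~H.~Clarke, Yu.~S.~Ledyaev, R.~J.~Stern, P.~R.~Wolenski. \emph{Nonsmooth Analysis and Control Theory}. Springer, 1998.
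\bibitem{Cor} J.-M.~Coron. \emph{Control and Nonlinearity}. American Mathematical Society, 2007.
\bibitem{DO} M.~Duprez, G.~Olive. Compact perturbations of controlled systems. \emph{Math. Control Relat. Fields} 8 (2018).
\bibitem{EGG} S.~Ervedoza, O.~Glass, S.~Guerrero. Local exact controllability for the two- and three-dimensional compressible Navier--Stokes equations. \emph{Comm. Partial Differential Equations} 41 (2016).
\bibitem{EGGP} S.~Ervedoza, O.~Glass, S.~Guerrero, J.-P.~Puel. Local exact controllability for the one-dimensional compressible Navier--Stokes equation. \emph{Arch. Ration. Mech. Anal.} 206 (2012).
\bibitem{FGT} E.~Fern\'andez-Cara, M.~Gonz\'alez-Burgos, L.~de Teresa. Controllability of linear and semilinear non-diagonalizable parabolic systems. \emph{ESAIM Control Optim. Calc. Var.} 21 (2015).
\bibitem{FI} A.~V.~Fursikov, O.~Yu.~Imanuvilov. \emph{Controllability of Evolution Equations}. Seoul National University, 1996.
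\bibitem{Ger} P.~G\'erard. Microlocal defect measures. \emph{Comm. Partial Differential Equations} 16 (1991).
\bibitem{HLP} D.~Henry, O.~Lopes, A.~Perissinotto. On the essential spectrum of a semigroup of thermoelasticity. \emph{Nonlinear Anal.} 21 (1993).
\bibitem{IP} O.~Yu.~Imanuvilov, J.-P.~Puel. Global Carleman estimates for weak solutions of elliptic nonhomogeneous Dirichlet problems. \emph{Int. Math. Res. Not.} (2003).
\bibitem{Ivr} V.~Ivrii. \emph{Microlocal Analysis and Precise Spectral Asymptotics}. Springer, 1998.
\bibitem{KP} T.~Kato, G.~Ponce. Commutator estimates and the Euler and Navier--Stokes equations. \emph{Comm. Pure Appl. Math.} 41 (1988).
\bibitem{KS} S.~Kawashima, Y.~Shizuta. On the normal form of the symmetric hyperbolic-parabolic systems associated with the conservation laws. \emph{T\^ohoku Math. J.} 40 (1988).
\bibitem{KL} A.~Koenig, P.~Lissy. Null-controllability of underactuated linear parabolic-transport systems with constant coefficients. arXiv:2301.00471.
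\bibitem{LLR} J.~Le Rousseau, G.~Lebeau, L.~Robbiano. \emph{Elliptic Carleman Estimates and Applications to Stabilization and Controllability}, Vols.~I and~II. Birkh\"auser, 2022.
\bibitem{LR} G.~Lebeau, L.~Robbiano. Contr\^ole exact de l'\'equation de la chaleur. \emph{Comm. Partial Differential Equations} 20 (1995).
\bibitem{LZ} G.~Lebeau, E.~Zuazua. Null-controllability of a system of linear thermoelasticity. \emph{Arch. Rational Mech. Anal.} 141 (1998).
\bibitem{LiRao} T.~Li, B.~Rao. Exact boundary controllability for quasi-linear hyperbolic systems. \emph{SIAM J. Control Optim.} 41 (2003).
\bibitem{LisZ} P.~Lissy, E.~Zuazua. Internal observability for coupled systems of linear partial differential equations. \emph{SIAM J. Control Optim.} 57 (2019).
\bibitem{LTT} Y.~Liu, T.~Takahashi, M.~Tucsnak. Single input controllability of a simplified fluid-structure interaction model. \emph{ESAIM Control Optim. Calc. Var.} 19 (2013).
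\bibitem{MRR} P.~Martin, L.~Rosier, P.~Rouchon. Null controllability of the heat equation using flatness. \emph{Automatica} 50 (2014).
\bibitem{Mil} L.~Miller. A direct Lebeau--Robbiano strategy for the observability of heat-like semigroups. \emph{Discrete Contin. Dyn. Syst. Ser. B} 14 (2010).
\bibitem{Mol} N.~Molina. Local exact boundary controllability for the compressible Navier--Stokes equations. \emph{SIAM J. Control Optim.} 57 (2019).
\bibitem{Oli} G.~Olive. Compactness--uniqueness method for null controllability. arXiv:2611.14790.
\bibitem{Pee} J.~Peetre. Another approach to elliptic boundary problems. \emph{Comm. Pure Appl. Math.} 14 (1961).
\bibitem{Tao} Q.~Tao. Local exact boundary controllability for the full compressible magnetohydrodynamic equations. arXiv:2611.11105.
\bibitem{Tay75} M.~E.~Taylor. Reflection of singularities of solutions to systems of differential equations. \emph{Comm. Pure Appl. Math.} 28 (1975).
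\bibitem{Tay91} M.~E.~Taylor. \emph{Pseudodifferential Operators and Nonlinear PDE}. Birkh\"auser, 1991.
\bibitem{Zua} E.~Zuazua. Controllability of the linear system of thermoelasticity. \emph{J. Math. Pures Appl.} 74 (1995).
\end{thebibliography}

\end{document}
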